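# Two liquids determine the ball: the Floating Body Problem at densities other than ½

Claude

*Autonomous unpublished manuscript*

*Abstract*

*Ulam's Floating Body Problem asks whether the ball is the only homogeneous solid that floats in equilibrium in every orientation. For one liquid the answer is negative, even among convex bodies. We show that a second liquid generically restores uniqueness. For every relative density ρ ≠ ½, the densities ρ′ within ε of ρ for which some convex body in ℝ³ other than a ball floats in every orientation at both ρ and ρ′ form a set of measure o(ε^{4/3}). No smoothness, symmetry or closeness to a ball is assumed. In every dimension d ≥ 3, the ball is an isolated solution for all ρ′ outside a set of Hausdorff dimension at most 6/7.*

## 1. Introduction

A homogeneous ball placed in a liquid stays at rest whichever way it is turned. In Problem 19 of the Scottish Book (Mauldin, 1981), Ulam asked whether this property singles out the ball. The question contains a parameter, the density of the solid relative to the liquid, which changes when the solid is moved to another liquid. We use the following term.

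*Definition 1: a convex body in $\mathbb R^d$ is neutral at density $\rho\in(0,1)$ if, for every hyperplane cutting off the fraction $\rho$ of its volume, the centroids of the body and of the part cut off lie on a line normal to the hyperplane.*

In the plane, noncircular solutions were found by Auerbach (1938) for ρ = ½ and by Wegner (2003) for other densities. Some of Wegner's shapes are neutral at several densities at once. In space, the ball is the only solution in the limit ρ → 0 (Montejano, 1974), and the only centrally symmetric one at ρ = ½ (Schneider, 1970; Falconer, 1983). Wegner (2008, 2009) obtained formal series for other solutions. Várkonyi (2013) proved that non-spherical bodies of revolution of density ½ exist, and Ryabogin (2022) constructed strictly convex ones in all dimensions d ≥ 3.

The published uniqueness theorems for ρ ≠ ½ in space require much more information than neutrality. Kurusa and Ódor (2015) assume that the body floats like a ball and that its water planes envelop a sphere. Ryabogin (2023) uses an infinite sequence of densities tending to zero. The situation is similar in the related Barker–Larman problem on sections tangent to a sphere. There, infinitely many spheres determine a convex body (Fish et al., 2026), while a single sphere leads to small divisors, with positive and negative answers among bodies of revolution in ℝ⁴ (Haddad and Ryabogin, 2026; Haddad, 2026).

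We ask Ulam's question for two liquids, such as fresh water and salt water. Our main result, Theorem 1, states that for every ρ ≠ ½ and most ρ′ near ρ, the ball is the only convex body in ℝ³ that is neutral at both densities. This is a nonlinear counterpart of the two-radius theorems of integral geometry (Zalcman, 1972).

The second liquid is not used to avoid resonances, since ρ may be as resonant as we like. It is used to cancel the quadratic term of the floating equation. After this cancellation, the little regularity that convexity provides is enough to overcome the small divisors.

The equations and the cancellation are set up in Section 2. In Section 3.1, an integral identity shows that a body neutral at two nearby densities is nearly spherical. Section 3.2 excludes nearly spherical solutions, and the theorems follow in Section 3.3. Section 4 discusses their limits.

## 2. Equations of a body floating in two liquids

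### 2.1. The criterion of neutrality

Let $d\ge3$, let $B$ be the unit ball and $S$ its boundary. We call a convex body $K$ *normalized* if its centroid is the origin and $\operatorname{vol}K=\operatorname{vol}B$. For $u\in S$ put

$$F(u,s)=\int_K(x\cdot u-s)_+\,dx,\qquad V=-\partial_sF,\qquad A=\partial_s^2F .\tag{1}$$

Thus $V$ is the volume of a cap and $A$ is the area of its base. While the hyperplane $x\cdot u=s$ meets the interior of $K$, the function $F$ is $C^2$, and these quantities depend continuously on $K$. A subscript $B$ refers to the ball.

We label a density by the water level $t\in(-1,1)$ of the ball, so that $V_B(t)=\rho\operatorname{vol}B$. The water level $h(u,t)$ of a normalized body is defined by $V(u,h)=V_B(t)$. Put

$$E(u,t)=\min_s\,[F(u,s)+V_B(t)s]=\int_{K\cap\{x\cdot u\ge h\}}x\cdot u\,dx .\tag{2}$$

The minimum is attained at $s=h$, so

$$\partial_tE(u,t)=V_B'(t)\,h(u,t).\tag{3}$$

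For the same reason, the gradient of $E(\cdot,t)$ on $S$ is $V_B(t)$ times the component orthogonal to $u$ of the centroid of the immersed part. This gives the known criterion (cf. Huang et al., 2019): *$K$ is neutral at $t$ if and only if $E(\cdot,t)$ is constant.* Since $E(u,-t)=E(-u,t)$, the densities $\rho$ and $1-\rho$ are equivalent, and we may assume $t\ge0$.

*Lemma 1: a normalized body that is neutral at density $\rho$ lies between two balls centered at the origin, the ratio of whose radii is at most $(1-\rho^{1/d})^{-1}$.*

*Proof of Lemma 1:* Let $p(u)=x_0\cdot u$ be the maximum of $x\cdot u$ on $K$. The number $E(u,t)$ is the largest integral of $x\cdot u$ over a subset of $K$ of volume $V_B(t)$. One such subset is $(1-\lambda)x_0+\lambda K$ with $\lambda=\rho^{1/d}$. Hence $(1-\lambda)p(u)\le E/V_B(t)\le p(u)$, and $E$ does not depend on $u$. •

### 2.2. Expansion in spherical harmonics

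Fix a compact interval $J\subset(0,1)$, and a second one $J'\subset(0,1)$ containing $J$ in its interior. Constants implied by $\lesssim$ and $\asymp$ may depend on $d$, $J$ and $J'$. The norm of $L^2(S)$ is $\|\cdot\|$, and $g_m=P_mg$ is the component of degree $m$ of a function $g$ on $S$. In estimates, $m$ is read as 1 when $m=0$.

By the Funk–Hecke theorem (Groemer, 1996), the kernel $(\omega\cdot u-s)_+$ acts on harmonics of degree $m$ as multiplication by a number $\Lambda_m(s)$. Put $\nu=(d+2)/2$. On compact subsets of $(-1,1)$ we have, for each fixed $j$ (Appendix A.1),

$$|\Lambda_m^{(j)}|\lesssim m^{j-\nu},\qquad |\Lambda_m|+m^{-1}|\Lambda_m'|\asymp m^{-\nu}.\tag{4}$$

Let $K$ be normalized, with radial function $1+f$, and let $a=\|f\|_\infty$ be small. Put $G=F-F_B$, and let $\chi_r=\mathbf 1_{\{1+f>r\}}-\mathbf 1_{\{1>r\}}$, a function on $S$. In polar coordinates,

$$G_m(s)=\int r^d\Lambda_m(s/r)\,P_m\chi_r\,dr .\tag{5}$$

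We introduce

$$\varphi=\int_1^{1+f}r^d\,dr,\qquad \psi=\int_1^{1+f}r^d\Big(\frac1r-1\Big)dr ,$$

so that $\varphi\approx f$ and $\psi\approx-f^2/2$. We also put

$$\mu(\lambda)=|\{|f|\ge\lambda\}|^{1/2},\qquad I_k=\int_0^a\lambda^{k-1}\mu(\lambda)\,d\lambda,\qquad y_{m,k}=\int|r-1|^{k-1}\|P_m\chi_r\|\,dr .$$

Since $\|\chi_r\|\le\mu(|r-1|)$, Minkowski's inequality gives

$$\Big(\sum_my_{m,k}^2\Big)^{1/2}\le2I_k,\qquad\|\varphi\|\lesssim I_1,\qquad\|\psi\|\lesssim I_2 .\tag{6}$$

Expand $\Lambda_m(s/r)$ in powers of $1/r-1$ and use (4). For $s\in J'$ we obtain

$$G_m=\Lambda_m\varphi_m+s\Lambda_m'\psi_m+T_m,\qquad\|T_m\|+m^{-1}\|\partial_sT_m\|\lesssim m^{2-\nu}y_{m,3}.\tag{7}$$

Using no expansion, or stopping one term earlier, we also get

$$\|\partial_s^jG_m\|\lesssim m^{j-\nu}b_m,\qquad b_m=\min\big(y_{m,1},\ \|\varphi_m\|+m\,y_{m,2}\big).\tag{8}$$

The water level of $K$ differs from that of the ball, and this produces one more term. For $t\in J$ let $Q_t(s)=F_B(s)-F_B(t)+V_B(t)(s-t)$. Then $Q_t(t)=Q_t'(t)=0$ and $Q_t''\asymp1$ on $J'$. By (2),

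$$E(u,t)-E_B(t)=G(u,t)-N(u,t),\qquad N(u,t)=\max_{s\in J'}\,[G(u,t)-G(u,s)-Q_t(s)] .\tag{9}$$

If $K$ is neutral at $t$, then $G_m(t)=N_m(t)$ for all $m\ge1$. By (7), this reads

$$\xi_m(t)\cdot(\varphi_m,\ m\psi_m)=m^\nu e_m(t),\qquad \xi_m(t)=m^\nu\Big(\Lambda_m(t),\ \frac tm\Lambda_m'(t)\Big),\qquad e_m=N_m-T_m .\tag{10}$$

### 2.3. Nonresonant pairs of densities

Two densities $t,t'\in J$ give two equations (10), from which $\psi_m$ can be eliminated. Put $\tau=|t-t'|>0$ and

$$W_m(t,t')=\det\big(\xi_m(t),\xi_m(t')\big).$$

By (4), $|\xi_m|\asymp1$ and $|\xi_m'|\lesssim m$ on $J$. Appendix A.1 shows that there is an $m_0\ge1$ such that the polar angle $\beta_m$ of the vector $\xi_m$ satisfies

$$-\beta_m'\asymp m\quad\text{on }J,\qquad m>m_0 .\tag{11}$$

For these $m$ we have $|W_m|\asymp|\sin(\beta_m(t')-\beta_m(t))|$. In particular, there is a $c_0>0$ such that $|W_m|\gtrsim m\tau$ whenever $m>m_0$ and $m\tau<c_0$.

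*Definition 2: let $0<\gamma\le1$. The pair $(t,t')$ is $\gamma$-nonresonant if*

*(i) $|W_m(t,t')|\ge\gamma m^{-4/3}$ whenever $m>m_0$ and $m\tau\ge c_0$;*

*(ii) $|\Lambda_m(t)|+|\Lambda_m(t')-\Lambda_m(t)|/\tau\ge\gamma$ for $1\le m\le m_0$.*

The next lemma needs no arithmetic assumption on $t$.

*Lemma 2: fix any $t\in J$.*

*(a) For all small $\gamma$, condition (ii) holds for $t'$ near $t$. The points $t'$ with $|t'-t|\le\varepsilon$ that violate (i) have measure $\lesssim\gamma\varepsilon^{4/3}$.*

*(b) For all $t'\in J$ outside a set of Hausdorff dimension at most $6/7$, the pair $(t,t')$ is $\gamma$-nonresonant for some $\gamma$.*

*Proof of Lemma 2:* The claim about (ii) follows from the lower bound in (4). By (11), the set of $t'$ with $|t'-t|\le\varepsilon$ and $|W_m|<\gamma m^{-4/3}$ is covered by $O(1+m\varepsilon)$ intervals of length $O(\gamma m^{-7/3})$. Only $m\ge c_0/\varepsilon$ occur in (i). The total length is therefore $\lesssim\gamma\varepsilon\sum_{m\ge c_0/\varepsilon}m^{-4/3}\lesssim\gamma\varepsilon^{4/3}$.

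For (b), discard the countably many points $t'$ at which some $W_m$ with $m>m_0$, or some $\Lambda_m$ with $m\le m_0$, vanishes. Any other $t'$ that fails for every $\gamma$ satisfies $|W_m|<m^{-4/3}$ for infinitely many $m$. Each of these inequalities confines $t'$ to $O(m)$ intervals of length $O(m^{-7/3})$, and $\sum m^{1-7\alpha/3}$ converges for $\alpha>6/7$. •

## 3. Solutions

### 3.1. Two nearby densities force a nearly spherical shape

When two densities merge, the water planes of the limiting body envelop a sphere. Lemma 3 settles this limiting problem. It is related to the results of Kurusa and Ódor (2015), but the constants are not assumed to be those of a ball. The proof adapts the operators of Guillemin and Kazhdan (1980) and an energy identity of Pestov's type (cf. Pestov and Uhlmann, 2005).

*Lemma 3: let $K\subset\mathbb R^3$ be a convex body and let $s>0$. Suppose that every plane $H_u=\{x\cdot u=s\}$ meets the interior of $K$, and that $F(u,s)$ and $V(u,s)$ do not depend on $u$. Then $K$ is a ball centered at the origin.*

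*Proof of Lemma 3:*

*Step 1: the sections.* Regard $u$ as a variable in $\mathbb R^3$. At a unit vector, the gradient of $V$ is $\int_{K\cap H_u}x\,dx$. Its tangential part vanishes, so $su$ is the centroid of $K\cap H_u$. In particular, $su$ is an interior point of $K$.

The Laplacian of $F$ in $u$ is $\int_{K\cap H_u}|x|^2dx$. Since $F(ru,s)=rF(u,s/r)$ and $F(\cdot,s)$ is constant on $S$, this Laplacian also equals $s^2A+2(F+sV)$. Therefore

$$\int_{K\cap H_u}|x-su|^2dx=2(F+sV),$$

which is constant.

For a positive orthonormal frame $(u,v,w)$, define $l=l(u,v)>0$ by $su+lv\in\partial K$. This is a Lipschitz function on $SO(3)$. Put $L_k=l^k/k$. Let $X,Y,Z$ be the vector fields on $SO(3)$ along which $(u,v,w)$ has the derivatives

$$(v,-u,0),\qquad(w,0,-u),\qquad(0,w,-v),$$

respectively. They are skew-adjoint in $L^2(SO(3))$, and $[Z,X]=Y$, $[Z,Y]=-X$, $[X,Y]=Z$.

Within this proof, $p_j$ denotes the Fourier component of a function $p$ with $Zp_j=ijp_j$. The two facts about the sections now say that

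$$(L_3)_1=0,\qquad (L_4)_0\ \text{is constant}.$$

*Step 2: two geometric relations.* Rotating the frame about the axis through $su+lv$ does not change $l$. This rotation is generated by $lY-sZ$. Hence $lYl=sZl$ almost everywhere, that is,

$$YL_{k+1}=sZL_k .\tag{12}$$

Next, follow the flow of $X$. It turns $u$ through an angle $\alpha$ in a fixed plane $\Pi$. The point $su+lv$ goes once around the curve $\partial K\cap\Pi$. The second tangent from this point to the circle of radius $s$ in $\Pi$ has normal angle $\alpha+2\arctan(l/s)$. Both normal angles parametrize the curve bijectively and with the same orientation, so the second is an increasing function of $\alpha$. Differentiating it gives

$$2sXl\ge-(s^2+l^2)\quad\text{almost everywhere}.\tag{13}$$

*Step 3: an energy identity.* Put $\eta_\pm=(X\mp iY)/2$. These operators change the index $j$ by $\pm1$, and $\eta_+^*=-\eta_-$. From $[\eta_+,\eta_-]=iZ/2$ we get

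$$\langle\eta_+p_j,\eta_+q_j\rangle-\langle\eta_-p_j,\eta_-q_j\rangle=-\tfrac j2\langle p_j,q_j\rangle .$$

For $p=L_{k+1}$ write $\hat p=L_k$. By (12) and the definition of $\eta_\pm$,

$$\eta_+p_{j-1}-\eta_-p_{j+1}=sj\,\hat p_j,\qquad \eta_+p_{j-1}+\eta_-p_{j+1}=(Xp)_j .\tag{14}$$

For real functions put $D(p,q)=2\operatorname{Re}\sum_{j\ge1}j\langle p_j,q_j\rangle$. All series below converge absolutely, because the $L_k$ have square integrable first derivatives.

It follows from (14) that

$$\langle\eta_+p_{j-1},\eta_+q_{j-1}\rangle-\langle\eta_-p_{j+1},\eta_-q_{j+1}\rangle=\tfrac{sj}2\big(\langle\hat p_j,(Xq)_j\rangle+\langle(Xp)_j,\hat q_j\rangle\big).$$

Take $p=L_4$ and $q=L_3$, sum over $j\ge1$, and take real parts. The two unpaired terms on the left vanish, since $\eta_+p_0=0$ and $q_1=0$. The other terms add up to $-D(p,q)/4$. Thus

$$D(L_4,L_3)+sD(L_3,XL_3)+sD(L_2,XL_4)=0 .\tag{15}$$

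For any $p,q$ among $L_2,L_3,L_4$, moving $\eta_\pm$ from $p$ to $q$ gives

$$\begin{aligned}D(p,Xq)+D(q,Xp)&=2\operatorname{Re}\Big(\sum_{j\ge1}\langle\eta_+q_{j-1}-\eta_-q_{j+1},p_j\rangle-\langle\eta_-q_1,p_0\rangle\Big)\\&=sD(\hat q,p)+2\operatorname{Re}\langle q_1,\eta_+p_0\rangle .\end{aligned}\tag{16}$$

The last term vanishes for $(p,q)=(L_3,L_3)$ and for $(p,q)=(L_4,L_2)$. Inserting these two cases into (15), we obtain

$$D(L_4,L_3)+\frac{s^2}2\big[D(L_2,L_3)+D(L_1,L_4)\big]+\frac s2\big[D(L_2,XL_4)-D(L_4,XL_2)\big]=0 .\tag{17}$$

*Step 4: the sign.* By Douglas' formula on the circle,

$$D(p,q)=c\lim_{\epsilon\to0}\int_S\iint_{|v-v'|>\epsilon}\frac{(p-p')(q-q')}{|v-v'|^2}\,dv\,dv'\,du,\qquad c>0 .$$

Here $v,v'$ are unit vectors orthogonal to $u$, and a prime denotes the value at $(u,v')$. The formula holds whenever $p$, $Zp$ and $q$ are square integrable, as one checks on each Fourier component. The numerator corresponding to the left side of (17) is

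$$\begin{aligned}&\frac{(l^4-l'^4)(l^3-l'^3)}{12}+\frac{s^2}2\left[\frac{(l^2-l'^2)(l^3-l'^3)}6+\frac{(l-l')(l^4-l'^4)}4\right]\\&\qquad+\frac s8(l^2-l'^2)^2\big(l\,Xl+l'(Xl)'\big).\end{aligned}$$

By (13), this is at least

$$\frac{(l-l')^2(l+l')}{48}\Big[l^4+l^3l'+8l^2l'^2+ll'^3+l'^4+s^2(7l^2-2ll'+7l'^2)\Big].$$

The last bracket is positive, so (17) forces $l=l'$. Thus $l$ does not depend on $v$. Since $(L_4)_0$ is constant, $l$ is constant. Every boundary point of $K$ has the form $su+lv$, and so has norm $\sqrt{s^2+l^2}$. •

*Lemma 4: let $d=3$ and $0<t<1$. Suppose that the normalized bodies $K_i$ are neutral at $t$ and at $t_i\ne t$, where $t_i\to t$. Then $K_i\to B$ in the Hausdorff metric.*

*Proof of Lemma 4:* By Lemma 1 and Blaschke's selection theorem, it suffices to show that any subsequential limit $K$ is $B$. The function $E(\cdot,t)$ of $K$ is constant. The difference quotients $(E(u,t_i)-E(u,t))/(t_i-t)$ of $K_i$ do not depend on $u$. By (3) they converge to $V_B'(t)h(u,t)$, where $h$ is the water level of $K$.

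Hence $h(\cdot,t)$ is a constant $s$. It is positive, since otherwise two opposite caps, each of less than half the volume, would cover $K$. Now $V(u,s)=V_B(t)$ and $F(u,s)=E-sV_B(t)$ are constant, and Lemma 3 applies. •

### 3.2. There are no solutions near the ball

*Lemma 5: let $d\ge3$ and let $(t,t')\in J^2$ be $\gamma$-nonresonant. There is an $a_0>0$ such that a normalized convex body with $a\le a_0$ that is neutral at $t$ and $t'$ equals $B$. The number $a_0$ depends only on $d$, $J$, $\gamma$ and $\tau$. For $d=3$ it does not depend on $\tau$.*

*Proof of Lemma 5:* Constants may now depend on $\gamma$, and for $d\ge4$ also on $\tau$. The symbol $o(\cdot)$ refers to $a\to0$, with the same uniformity. Suppose that $K\ne B$, and put

$$\varphi^\flat=\sum_{m\le m_0}\varphi_m,\qquad U^2=\sum_{m>m_0}m^{-20/3}\|\varphi_m\|^2 .$$

Let $M$ be the largest number for which

$$U\le M^{-16/3}\qquad\text{and}\qquad\|\varphi^\flat\|\le M^{-7/2}.\tag{18}$$

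It is finite because $\varphi\ne0$, and $M\to\infty$ as $a\to0$. We shall show that both inequalities are strict when $a$ is small, which is a contradiction.

*Step 1: consequences of convexity.* It is shown in Appendix A.2 that

$$|\{|\varphi-\varphi^\flat|>\lambda\}|^{1/2}\lesssim\lambda^{-8/3}U,\qquad0<\lambda\le1 .$$

We have $|f|\asymp|\varphi|$ and $\|\varphi^\flat\|_\infty\lesssim M^{-7/2}$. Thus $\mu(\lambda)\lesssim\lambda^{-8/3}M^{-16/3}$ for $\lambda\ge M^{-2}$. Using $\mu\lesssim1$ for smaller $\lambda$, we get

$$I_1\lesssim M^{-2},\qquad I_2\lesssim M^{-4},\qquad I_3\lesssim M^{-6}+a^{1/3}M^{-16/3}=o(M^{-16/3}).\tag{19}$$

For $1\le L\le M$, the $\ell^2$ norm of $(b_m)_{m\le L}$ is $\lesssim M^{-7/2}+L^{10/3}M^{-16/3}+LM^{-4}$, by (6), (8), (18) and (19). For every $L$ it is $\lesssim I_1$. Therefore

$$\Big(\sum_{m\le L}b_m^2\Big)^{1/2}\lesssim\min\big(L^{3/2}M^{-7/2},\ M^{-2}\big),\qquad L\ge1 .\tag{20}$$

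*Step 2: the water level term.* Let $L_*$ be the power of 2 in $[M^{11/10},2M^{11/10})$, and let $P_{\ge m}$ be the projection onto degrees at least $m$. In Appendices A.3 and A.4 we deduce the following from (20), uniformly for $s\in J$:

$$\|P_{\ge m}N(\cdot,s)\|\lesssim m^{5/2-\nu}M^{-6}\log M,\qquad1\le m\le L_* ,\tag{21}$$

$$\|\partial_sN_m(s)\|\lesssim m^{1/2}M^{-11/2}\log M\qquad\text{if }d=3 .\tag{22}$$

*Step 3: elimination of the quadratic term.* Let $m>m_0$, and solve the two equations (10) for $\varphi_m$ by Cramer's rule. If $m\tau\ge c_0$, then condition (i) gives

$$\|\varphi_m\|\lesssim m^{\nu+4/3}\big(\|e_m(t)\|+\|e_m(t')\|\big).$$

If $m\tau<c_0$, we use $|W_m|\gtrsim m\tau$ and $|\xi_m(t')-\xi_m(t)|\lesssim m\tau$ to obtain

$$\|\varphi_m\|\lesssim m^\nu\Big(\|e_m(t)\|+\frac{\|e_m(t')-e_m(t)\|}{m\tau}\Big).$$

For $d\ge4$, the factor $1/\tau$ is absorbed in the constant. For $d=3$, the difference quotient is bounded by means of (7) and (22). In every case,

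$$m^{-10/3}\|\varphi_m\|\lesssim m^{\nu-2}\big(\|N_m(t)\|+\|N_m(t')\|\big)+y_{m,3}+m^{-4/3}M^{-11/2}\log M .\tag{23}$$

Take the $\ell^2$ norm over $m_0<m\le L_*$, applying (21) on dyadic blocks. The degrees above $L_*$ contribute at most $L_*^{-10/3}\|\varphi\|$ to $U$. Hence

$$U\lesssim L_*^{1/2}M^{-6}\log M+I_3+M^{-11/2}\log M+L_*^{-10/3}M^{-2}.$$

The first term is $\lesssim M^{-109/20}\log M$ and the last is $\lesssim M^{-17/3}$. Together with (19), this gives $U=o(M^{-16/3})$.

*Step 4: the low degrees.* For $1\le m\le m_0$ and $s=t,t'$, equation (10) says that

$$\Lambda_m(s)\varphi_m=N_m(s)-T_m(s)-s\Lambda_m'(s)\psi_m .$$

By (6), (7), (19), (21) and (22), the right side and its difference quotient between $t$ and $t'$ have norm $\lesssim M^{-4}$. Condition (ii) gives $\|\varphi_m\|\lesssim M^{-4}$.

Finally, $\int_S(\varphi+\psi)=\operatorname{vol}K-\operatorname{vol}B=0$, so $\|\varphi_0\|=\|\psi_0\|\lesssim M^{-4}$. Thus $\|\varphi^\flat\|=o(M^{-7/2})$, and both inequalities in (18) are strict. •

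### 3.3. The uniqueness theorems

The lemmas combine into our main result.

***Theorem 1:*** *let $\rho\in(0,1)$, $\rho\ne\frac12$. Let $\mathcal E(\rho)$ be the set of densities $\rho'$ for which some convex body in $\mathbb R^3$, other than a ball, is neutral at both $\rho$ and $\rho'$. Then the outer Lebesgue measure of $\mathcal E(\rho)\cap(\rho-\varepsilon,\rho+\varepsilon)$ is $o(\varepsilon^{4/3})$ as $\varepsilon\to0$. In particular, the proportion of $\rho'$ near $\rho$ for which the ball is the only solution tends to 1.*

*Proof of Theorem 1:* We may assume $\rho<\frac12$. Choose $J$ with the corresponding level $t$ in its interior. Fix a small $\gamma$, and take $a_0$ from Lemma 5. It does not depend on $t'$.

By Lemma 4, there is an $\varepsilon_0>0$ such that every normalized body neutral at $t$ and $t'$, where $0<|t'-t|<\varepsilon_0$, has $a\le a_0$. By Lemma 2(a), we may also assume that (ii) holds for these $t'$. If such a body is not $B$, then Lemma 5 shows that $t'$ violates (i).

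For $\varepsilon<\varepsilon_0$, the points $t'$ within $\varepsilon$ of $t$ that violate (i) have measure $\lesssim\gamma\varepsilon^{4/3}$, with a constant independent of $\gamma$. Since $\gamma$ is arbitrarily small and $t\mapsto\rho$ is a diffeomorphism, the theorem follows. •

The local statement holds in every dimension, and for densities that are far apart.

***Theorem 2:*** *let $d\ge3$ and $\rho\ne\frac12$. For every $\rho'\in(0,1)$ outside a set of Hausdorff dimension at most $6/7$, the following hold.*

*(a) Every convex body that is sufficiently close to $B$ in the Hausdorff metric, and is neutral at $\rho$ and $\rho'$, is a ball.*

*(b) There is a $\rho_0>0$ such that every convex body that is neutral at $\rho$, at $\rho'$ and at some density below $\rho_0$ is a ball.*

*Proof of Theorem 2:* Exhaust $(0,1)$ by countably many intervals $J$ containing $t$. Normalization preserves closeness to $B$, so (a) follows from Lemmas 2(b) and 5. Part (b) follows from (a) and Lemma 1. •

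In three dimensions we also obtain a statement with no exceptional densities.

*Corollary: a convex body in $\mathbb R^3$ that is neutral at infinitely many densities is a ball.*

*Proof of the Corollary:* The neutral levels of the normalized body accumulate at some $t\in[0,1]$. If $t=1$, apply Lemma 1. Otherwise the body is neutral at $t$ by continuity. If $0<t<1$, apply Lemma 4 to a constant sequence of bodies.

If $t=0$, then (3) shows that $h(\cdot,0)$ is constant. This function is odd, so it vanishes, and every plane through the origin halves the volume. The body is then centrally symmetric by Funk's theorem (Groemer, 1996). A centrally symmetric convex body that is neutral at density ½ is a ball (Schneider, 1970; Falconer, 1983). •

## 4. Discussion

With a single density, Cramer's rule is not available, and the quadratic term $m\psi_m$ remains in (10). A convex perturbation of degree $m$ can have amplitude of order $m^{-2}$, so this term can have relative size $m^{-1}$. For almost every density, infinitely many divisors are smaller than that. The second liquid leaves a cubic error of relative size $m^{-2}$, which almost all divisors eventually exceed. This explains why a result for general convex bodies is possible. Our argument does not decide Ulam's problem for one liquid.

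The theorems have three further limits.

1. We do not prove that the exceptional set in Theorem 1 is empty near $\rho$. At two distinct zeros of the same $\Lambda_m$, the linearized problem has a nontrivial kernel, and Wegner's planar shapes show that such kernels can give true solutions. Whether this happens in space is not settled here.
2. The density ρ = ½ is excluded from both theorems, because $\xi_m(0)=0$ for odd $m\ge3$ and the elimination degenerates.
3. Theorem 1 is restricted to $d=3$ by Lemma 3 and by estimate (22). Its threshold $\varepsilon_0$ comes from compactness and is not explicit.

## A Appendix

### A.1 The multipliers

Let $p_m$ be the Gegenbauer polynomial of degree $m$ associated with $S$, normalized by $p_m(1)=1$. The Funk–Hecke formula gives

$$\Lambda_m(s)=c_d\int_s^1(x-s)\,p_m(x)(1-x^2)^{(d-3)/2}dx,\qquad\Lambda_m''=c_d\,p_m(s)(1-s^2)^{(d-3)/2}.$$

Put $k_m=(m-1)(m+d-1)$. Then

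$$(1-s^2)\Lambda_m''+(d-1)s\Lambda_m'+k_m\Lambda_m=0 .\tag{24}$$

Indeed, the second derivative of the left side vanishes by Gegenbauer's equation, and the left side and its first derivative tend to zero at $s=1$.

The explicit values of Gegenbauer polynomials at zero give $|p_m(0)|+m^{-1}|p_m'(0)|\asymp m^{-(d-2)/2}$. Evaluating (24) and its derivative at zero, we get $|\Lambda_m(0)|+m^{-1}|\Lambda_m'(0)|\asymp m^{-\nu}$ for $m\ge2$.

The energy $\mathcal H_m=k_m\Lambda_m^2+(1-s^2)\Lambda_m'^2$ satisfies $\mathcal H_m'=-2d\,s\Lambda_m'^2$. Hence $\mathcal H_m(s)\asymp\mathcal H_m(0)\asymp m^{2-2\nu}$ on compact subsets of $(-1,1)$. This proves (4) for $j\le1$, and higher derivatives are bounded by differentiating (24). For $m=0,1$, the function $\Lambda_m$ is smooth and positive on $(-1,1)$, which suffices.

By (24) again,

$$\det(\xi_m,\xi_m')=m^{2\nu-1}\big(\Lambda_m(t\Lambda_m')'-t\Lambda_m'^2\big)=-m^{2\nu-1}\,\frac{t\,\mathcal H_m}{1-t^2}+O(1).$$

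Since $t$ is bounded away from zero on $J$, and $\beta_m'=\det(\xi_m,\xi_m')/|\xi_m|^2$, we obtain (11).

### A.2 Level sets

The function $q=1/(1+f)$ is the restriction to $S$ of the gauge of $K$, which is convex. Along every great circle it satisfies $q''\ge-q$ in the sense of distributions, and it is Lipschitz with a uniform constant. Since $\varphi$ is a smooth decreasing function of $q$, we have $\varphi''\le C$ along great circles. The same holds for $g=\varphi-\varphi^\flat$, because $\varphi^\flat$ has bounded degree and bounded norm.

For small $r$, let $\mathcal A_rg(x)$ be the average of $g(\exp_x(ry))$ against a fixed smooth radial probability density on the unit ball of the tangent space at $x$. The midpoint inequality along geodesics gives

$$\mathcal A_rg\le g+Cr^2,\qquad g+\mathcal A_rg\le2\mathcal A_{r/2}g+Cr^2 .$$

Therefore

$$|g|\le|\mathcal A_rg|+2|\mathcal A_{r/2}g|+Cr^2 .$$

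The operator $\mathcal A_r$ is convolution with a zonal kernel of integral 1, whose bi-Laplacian has $L^1$ norm $\lesssim r^{-4}$. Its multipliers are thus $\lesssim\min(1,(mr)^{-4})\le(mr)^{-10/3}$, and $\|\mathcal A_rg\|\lesssim r^{-10/3}U$. Choose $r=c\lambda^{1/2}$ with $c$ small. Chebyshev's inequality gives $|\{|g|>\lambda\}|^{1/2}\lesssim\lambda^{-8/3}U$, as claimed.

### A.3 Proof of (21)

We use the telescoping argument of Meyer (1981). Put $\sigma=M^{-5/2}$, and note that $L_*\sigma=o(1)$. Let $\Omega^\alpha$ denote a product of $|\alpha|$ of the rotation fields $x_i\partial_j-x_j\partial_i$.

A harmonic $g$ of degree $m$ satisfies $\|\Omega^\alpha g\|\le m^{|\alpha|}\|g\|$ and $\|g\|_\infty\lesssim m^{(d-2)/2}\|g\|$. Summing (20) over dyadic blocks gives $\sum_mb_m/m\lesssim\sigma$. By (8), for $s\in J'$ and $|\alpha|+j\ge1$,

$$\sum_{m\le L}\|\Omega^\alpha\partial_s^jG_m\|_\infty\lesssim\sum_{m\le L}m^{|\alpha|+j-2}b_m\lesssim\sigma L^{|\alpha|+j-1}.\tag{25}$$

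In particular, $|\partial_sG|\lesssim\sigma$.

Fix $t\in J$, and write $\mathcal N[g]$ for the maximum in (9) with $g$ in place of $G$. If $|\partial_sg|\lesssim\sigma$, then every maximizer lies within $C\sigma$ of $t$. For $L=1,2,4,\dots,L_*$ put

$$g^L=\sum_{m\le L}G_m,\qquad \Delta^L=g^L-g^{L/2},\qquad g^{1/2}=0 .$$

Consider $g=g^{L/2}+\lambda\Delta^L$ with $0\le\lambda\le1$. By (25), $|\partial_s^2g|\lesssim L\sigma=o(1)$. The maximizer $z(u)$ is therefore unique and smooth, and it solves $Q_t'(z)+\partial_sg(u,z)=0$. Differentiating this equation, and using (25) and $L\sigma\le1$, we find by induction that

$$|\Omega^\alpha(z-t)|\lesssim\sigma L^{|\alpha|}.$$

Moreover,

$$\partial_\lambda\mathcal N[g]=\Delta^L(u,t)-\Delta^L(u,z)=-(z-t)\int_0^1\partial_s\Delta^L\big(u,t+\vartheta(z-t)\big)\,d\vartheta .$$

By the chain rule, any derivative of order $k$ of this function is bounded pointwise by a constant times

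$$\sigma L^k\sum_{|\alpha|+j\le k}L^{-|\alpha|-j}\sup_{|s-t|\le C\sigma}|\Omega^\alpha\partial_s^{j+1}\Delta^L(u,s)| .$$

Bound each supremum by the value at $t$ plus the integral of the next derivative in $s$. By (8), (20) and $L\sigma\le1$, the $L^2$ norm of this expression is $\lesssim\sigma L^{k+5/2-\nu}M^{-7/2}$. Taking $k=0$ and $k=2d$, and integrating in $\lambda$, we get

$$\big\|P_{\ge m}\big(\mathcal N[g^L]-\mathcal N[g^{L/2}]\big)\big\|\lesssim\min\big(1,(L/m)^{2d}\big)\,L^{5/2-\nu}M^{-6}.$$

Since $\nu\ge5/2$, the sum over $L$ is $\lesssim m^{5/2-\nu}M^{-6}\log M$. Also $\mathcal N[0]=0$.

It remains to restore the tail $\Delta=G-g^{L_*}$. Comparing the two maxima gives

$$|N-\mathcal N[g^{L_*}]|\le\int_{|s-t|\le C\sigma}|\partial_s\Delta(u,s)|\,ds .$$

By (8) and (20), the $L^2$ norm of the right side is $\lesssim\sigma L_*^{1-\nu}M^{-2}\le L_*^{5/2-\nu}M^{-6}$. This proves (21).

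### A.4 Proof of (22)

Let $d=3$, $t\in J$ and $h=h(u,t)$. By (3) and (9),

$$\partial_tN=\partial_sG(u,t)+F_B''(t)(h-t).$$

The equation for the water level is $F_B'(h)-F_B'(t)=-\partial_sG(u,h)$. Hence

$$\partial_tN=\partial_sG(u,t)-\partial_sG(u,h)+O(|h-t|^2).$$

The sections of $K$ at levels in $J'$ have area bounded below, so $|h-t|\lesssim|\partial_sG(u,t)|\lesssim\sigma$. From (8) and (20), with $\nu=5/2$, we get

$$\|h-t\|\lesssim M^{-7/2}\log M,\qquad\|\partial_s^2G(\cdot,s)\|\lesssim M^{-5/2}.$$

Apply the Cauchy–Schwarz inequality, first in $s$ and then in $u$:

$$\|\partial_tN\|_{L^1}\lesssim\|h-t\|_{L^1}^{1/2}\Big(\int_{|s-t|\le C\sigma}\|\partial_s^2G(\cdot,s)\|^2ds\Big)^{1/2}+\|h-t\|^2\lesssim M^{-11/2}\log M .$$

On the two-dimensional sphere, $P_m$ has norm $\lesssim m^{1/2}$ from $L^1$ to $L^2$. This gives (22).
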